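# Target Set Selection and Monotone Circuit Satisfiability Are NP-Hard to Approximate within $N^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$, it is NP-hard to distinguish $N$-vertex networks that can be fully activated by $N^{\varepsilon}$ seeds from those that need $N^{1-\varepsilon}$ seeds. This holds for subcubic graphs, for bootstrap percolation with any fixed threshold at least two, and for majority thresholds. The same gap holds for power domination and for the minimum weight of a satisfying assignment of a monotone circuit of size $N$. The exponent is optimal. The best previous factors were $N^{o(1)}$ under $\mathrm P\ne\mathrm{NP}$ and, for target set selection, $N^{1/2-\varepsilon}$ under an average-case conjecture. The reduction is deterministic and does not use the PCP theorem. Its core is a monotone cascade that remembers only its previous round.

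## 1. Introduction

In **Target Set Selection** (TSS) we are given an undirected graph with thresholds $1\le t(v)\le\deg v$. A set of seeds is active in round 0. In each later round, a vertex $v$ with at least $t(v)$ active neighbours becomes active and stays so. A *target set* is a seed set that eventually activates every vertex. The goal is to find a smallest one.

In **Minimum Monotone Satisfying Assignment** (MMSA) we are given a circuit $C$ of binary AND and OR gates, without constants. We identify an assignment with its set of true inputs, and $\operatorname{opt}(C)$ is the least size of an accepted set. The size of $C$ counts both inputs and gates.

In **Power Dominating Set**, a chosen vertex set first observes its closed neighbourhood. Then, repeatedly, an observed vertex with exactly one unobserved neighbour makes that neighbour observed. The goal is to find a smallest set that observes the whole graph.

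Throughout, $N$ is the number of vertices or the circuit size, and logarithms are binary. We write $\mathrm{QP}=\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$ and $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.

### Previous results

- **TSS.** Chen [7] proved hardness within $2^{\log^{1-\varepsilon}N}$ unless $\mathrm{NP}\subseteq\mathrm{QP}$, including for majority thresholds and for thresholds at most two. Gargano, Hell, Peters and Vaccaro [11] extended this factor to diffusion with time windows. Reductions from MMSA give the same factor under $\mathrm P\neq\mathrm{NP}$; see [10]. Charikar, Naamad and Wirth [6] obtained $N^{1/2-\varepsilon}$, assuming a conjecture on planted dense subgraphs.
- **MMSA.** The factor $2^{\log^{1-o(1)}N}$ is NP-hard, by Alekhnovich, Buss, Moran and Pitassi [2] and Dinur and Safra [9]. See [12] for a 2026 account. Under the planted conjecture, [6] gives $N^{1/3-\varepsilon}$, or exponent $1/2-\varepsilon$ in the number of inputs. For unbounded fan-in circuits of fixed depth, Chlamtáč, Makarychev and Vakilian [8] give an $\tilde O(N^{1-\delta})$-approximation, with $\delta$ exponentially small in the depth.
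- **Power domination.** Aazami and Stilp [1] proved hardness within $2^{\log^{1-\varepsilon}N}$ unless $\mathrm{NP}\subseteq\mathrm{QP}$.

Umans [16] proved polynomial-factor hardness for circuits that compute monotone functions but may contain negations. That is a different problem, since threshold diffusion cannot simulate those negations.

To my knowledge, it was open for each of the three problems whether any factor $N^{\delta}$ is NP-hard, and whether any factor $N^{1-\delta}$ is achievable, for a constant $\delta>0$.

### New results

Call a minimization problem **$g$-hard** if no polynomial-time algorithm distinguishes instances with optimum at most $g(N)$ from those with optimum at least $N/g(N)$. This excludes every approximation ratio below $N/g(N)^2$.

**Theorem 1.** MMSA is

1. $N^{\varepsilon}$-hard for every $\varepsilon>0$, unless $\mathrm P=\mathrm{NP}$;
2. $2^{(\log N)^{\varepsilon}}$-hard for every $\varepsilon>0$, unless $\mathrm{NP}\subseteq\mathrm{QP}$;
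3. $2^{\kappa(\log\log N)^2}$-hard for some constant $\kappa$, unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$.

**Theorem 2.** Let $\varepsilon>0$. Each problem below is $N^\varepsilon$-hard unless $\mathrm P=\mathrm{NP}$, and $2^{(\log N)^{1/2+\varepsilon}}$-hard unless $\mathrm{NP}\subseteq\mathrm{QP}$.

- **(a)** TSS on bipartite graphs of maximum degree 3, with thresholds in $\{1,2\}$.
- **(b)** For each fixed $\rho\ge2$, TSS on bounded-degree bipartite graphs with all thresholds equal to $\rho$. This is the minimum contagious set problem of bootstrap percolation.
- **(c)** TSS with majority thresholds, either $\lceil\deg v/2\rceil$ or $\lfloor\deg v/2\rfloor+1$.
- **(d)** Power Dominating Set.

In the *window-$\lambda$ process* of [11], a vertex activated in round $\tau$ counts towards its neighbours' thresholds only in rounds $\tau+1,\dots,\tau+\lambda$. Ordinary TSS is the case $\lambda=\infty$. A single construction is hard for all windows at once.

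**Theorem 3.** For every $\varepsilon>0$, it is NP-hard to distinguish the following cases for graphs with thresholds in $\{1,2\}$.

- One set of at most $N^\varepsilon$ seeds activates every vertex within $N^\varepsilon$ rounds, for every $\lambda\in\{1,2,\dots,\infty\}$.
- For every $\lambda$, every target set has at least $N^{1-\varepsilon}$ vertices.

For comparison, a folklore algorithm achieves ratio $O(N/\log N)$ for the problems of Theorems 1 and 2. Split the ground set into $\lceil\log N\rceil$ nearly equal blocks and return the smallest feasible union of blocks. The blocks that meet an optimal solution form one such union.

### Method and credits

Our construction resembles the model of Gargano et al. [11]: a cascade that sees only a bounded window of its past. They impose this as a modelling constraint. Here it is a property of the circuit.

Our circuit extends a set of candidate assignments by one bit per round. It stores the candidates in one hash table for every hash seed, and it builds each round's tables from those of the previous round alone. A gate therefore depends on at most two hash seeds, rather than on a growing history of seeds. This keeps the size polynomial and loses no soundness from round to round.

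We then place copies of this circuit on the lines of a grid, with output-to-input feedback as in [7, 11]. Theorem 3 also develops the delay paths of [11].

Several other ingredients have precedents.

- Encoding a witness by its neighbourhood in a disperser is due to Umans [16].
- Taking an AND over a perfect hash family is due to Marx [15]. Lin and Zheng [14] combine such hashing with list recovery in the parameterized setting.
- Amplifying an MMSA gap by composition appears in [2].
- The polynomial argument in Section 4 is the lower bound for line percolation of Balister, Bollobás, Lee and Narayanan [3].
- Simulating circuits by one-way gadgets is standard [4, 5, 7]. We give versions with linear overhead.

Beyond textbook facts, the only result used without proof is the following. It is the extractor of Guruswami, Umans and Vadhan [13], with min-entropy $2b$, output length $b$ and error $1/4$.

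**Fact 4 ([13]).** For all integers $1\le b\le n/2$ there is a map $E:\{0,1\}^n\times[D]\to\{0,1\}^b$, with $D=n^{O(1)}$ and uniformly computable in time $n^{O(1)}$, with the following property. If $W\subseteq\{0,1\}^n$ and $|W|\ge2^{2b}$, then $E(w,d)$, for uniform $(w,d)\in W\times[D]$, is within statistical distance $1/4$ of uniform. The implied constants do not depend on $b$.

## 2. A monotone cascade with a one-round memory

Let $\varphi$ be a 3-CNF formula with $n$ variables and $O(n^3)$ clauses. By padding, assume that $n$ is a sufficiently large power of two.

**Proposition 5.** There is an absolute integer constant $c\ge2$ with the following property. Given $\varphi$ and a power of two $m$ with $n\le m\le2^{n/2}$, one can construct in time $m^{O(1)}$ a monotone circuit $C_m$ with $m$ inputs, size at most $m^c$ and depth at most $n^c$, such that:

- if $\varphi$ is satisfiable, then $\operatorname{opt}(C_m)\le n^c$;
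- if $\varphi$ is unsatisfiable, then $\operatorname{opt}(C_m)>m/2$.

The bound in the satisfiable case does not depend on $m$. The rest of this section proves the proposition.

### 2.1 The search to be simulated

Apply Fact 4 with $b=\log m$. Put
$$U=\{0,1\}^b,\qquad \Gamma(w)=\{E(w,d):d\in[D]\}.$$
The circuit has inputs $y_u$ for $u\in U$. Let $Y\subseteq U$ be the set of true inputs, and call $Y$ *sparse* if $|Y|\le m/2$.

For $v\in\{0,1\}^n$, let $\sigma_{j,\beta}(v)$ be $v$ with its $j$-th bit set to $\beta$. Define $W_0=\{0^n\}$ and, for $1\le j\le n$,
$$W_j=\{\sigma_{j,\beta}(v):\ v\in W_{j-1},\ \beta\in\{0,1\},\ \Gamma(\sigma_{j,\beta}(v))\subseteq Y\}.$$

If $Y$ is sparse, then $|W_j|<m^2$ for every $j$. This is clear for $j=0$. For $j\geq1$, the map $E$ sends all of $W_j\times[D]$ into $Y$. Its output on that set is thus at distance at least $1/2$ from uniform, and Fact 4 gives the bound.

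Choose a prime $p$ with $nm^4<p\le2nm^4$. For $s\in\mathbb F_p$ let
$$h_s(w)=\sum_{i=1}^n w_is^{i-1}\in\mathbb F_p.$$
Two distinct strings collide for fewer than $n$ values of $s$. A set of fewer than $m^2$ strings has fewer than $m^4$ pairs. Hence:

$$\text{If $Y$ is sparse, then for each $j$ some $h_s$ is injective on $W_j$.}\tag{1}$$

### 2.2 Registers

A *register* is a vector $R$ of $2n$ wires $R[i,e]$, for $i\in[n]$ and $e\in\{0,1\}$. A string $w$ is encoded by the register value $\langle w\rangle$, where $\langle w\rangle[i,e]=1$ exactly when $w_i=e$. Register values are compared coordinatewise. For now we allow constant wires.

Every Boolean circuit $P$ on $n$ inputs, with negations allowed, yields a monotone circuit $\widehat P$ on one register such that
$$\widehat P(\langle w\rangle)=P(w),\qquad \widehat P(\mathbf 0)=0.\tag{2}$$
To construct it, compute each gate of $P$ and its complement by De Morgan's laws, reading $w_i$ from $R[i,1]$ and $\neg w_i$ from $R[i,0]$. Then AND the result with $R[1,0]\vee R[1,1]$. The size increases by a constant factor.

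On all other register values, we use only that $\widehat P$ is monotone.

### 2.3 The circuit

For $0\le j\le n$ and $s,a\in\mathbb F_p$ we build a register $R^j_{s,a}$. It represents bucket $a$ of the hash table with seed $s$ in round $j$.

The registers of round 0 are constants: $R^0_{s,0}=\langle0^n\rangle$, and $R^0_{s,a}=\mathbf 0$ for $a\ne0$.

Let $j\ge1$. Write $Q_{j,\beta,d,u}(v)$ for the predicate $E(\sigma_{j,\beta}(v),d)=u$, and set
$$\mathrm{OK}^j_{s,a,\beta}=\bigwedge_{d\in[D]}\ \bigvee_{u\in U}\Big(y_u\wedge\widehat{Q}_{j,\beta,d,u}(R^{j-1}_{s,a})\Big).$$
If $R^{j-1}_{s,a}=\langle v\rangle$, this gate is true exactly when $\Gamma(\sigma_{j,\beta}(v))\subseteq Y$.

For a predicate $P$ on $\{0,1\}^n$, given by a circuit, define
$$X_j(P)=\bigwedge_{s\in\mathbb F_p}\ \bigvee_{a\in\mathbb F_p}\ \bigvee_{\beta\in\{0,1\}}\Big(\mathrm{OK}^j_{s,a,\beta}\wedge\widehat{P\circ\sigma_{j,\beta}}\,(R^{j-1}_{s,a})\Big).\tag{3}$$

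The registers of round $j$ are
$$R^j_{s',a'}[i,e]=X_j\big(w\mapsto[\,h_{s'}(w)=a'\text{ and }w_i=e\,]\big).\tag{4}$$

Finally, let
$$C_m=X_n(\varphi)\ \vee\ \bigwedge_{u\in U}y_u .$$

### 2.4 Correctness

**Lemma 6.** For every input $Y$, all $s,a\in\mathbb F_p$ and every predicate $P$,
$$R^j_{s,a}\ \ge\ \bigvee\{\langle w\rangle:w\in W_j,\ h_s(w)=a\}\qquad(0\le j\le n),\tag{5}$$
$$X_j(P)\ \ge\ [\,\exists w\in W_j:P(w)\,]\qquad(1\le j\le n).\tag{6}$$
If $Y$ is sparse, both are equalities.

*Proof.* For $j=0$, (5) is an equality by construction. By (4), statement (6) for $j$ implies (5) for $j$, and equality carries over. It therefore suffices to derive (6) for $j$ from (5) for $j-1$.

*The inequality.* Suppose $w\in W_j$ satisfies $P$. Write $w=\sigma_{j,\beta}(v)$ with $v\in W_{j-1}$. Given any $s$, take $a=h_s(v)$. Then $R^{j-1}_{s,a}\ge\langle v\rangle$.

If this register were exactly $\langle v\rangle$, the term $(a,\beta)$ of (3) would be true by (2), since $\Gamma(w)\subseteq Y$ and $P(w)=1$. The term is monotone in the register, so it is true. As $s$ was arbitrary, $X_j(P)=1$.

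*Equality.* Suppose $Y$ is sparse and $X_j(P)=1$. By (1), choose $s$ such that $h_s$ is injective on $W_{j-1}$. By equality in (5), each register $R^{j-1}_{s,a}$ for this $s$ is either $\mathbf 0$ or $\langle v\rangle$ for a single $v\in W_{j-1}$.

Some term $(a,\beta)$ of (3) is true for this $s$. By (2), its register is not $\mathbf 0$, so it equals some $\langle v\rangle$. Put $w=\sigma_{j,\beta}(v)$. The truth of the term says that $\Gamma(w)\subseteq Y$ and $P(w)=1$. Thus $w\in W_j$ and $w$ satisfies $P$. ∎

*Proof of Proposition 5.* Suppose $w$ satisfies $\varphi$. Let $w^{(j)}=w_1\cdots w_j0^{n-j}$ and
$$Y=\bigcup_{j=1}^n\Gamma(w^{(j)}).$$
By induction, $w^{(j)}\in W_j$ for every $j$. By (6), $C_m$ accepts $Y$, and $|Y|\le nD=n^{O(1)}$.

Suppose $\varphi$ is unsatisfiable. For every sparse $Y$, equality in (6) gives $X_n(\varphi)=0$. So $C_m$ rejects every sparse set.

Every predicate used has a circuit of size $n^{O(1)}$, constructible in that time, because $\log p=O(n)$. There are $O(n^2p^2)$ expressions of the form (3), each with $2p^2$ terms. There are $2np^2$ OK gates, each with $Dm$ terms. Since $n\le m$, the size and the construction time are $m^{O(1)}$.

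Implement the large ANDs and ORs by balanced binary trees. Each of the $n$ rounds then has depth $n^{O(1)}$.

It remains to remove constants. The circuit accepts $U$. It rejects $\emptyset$, because $\emptyset$ is sparse and gives $W_n=\emptyset$. So it computes a nonconstant function, and propagating the constants eliminates them. We keep all $m$ inputs. If the output has become an input $y$, we replace it by $y\vee y$, so that the output is always a gate. ∎

## 3. Proof of Theorem 1

Proposition 5 gives a nearly optimal gap in terms of the number of inputs. We now make the size nearly equal to the number of inputs.

Let $F\circ G$ be obtained by replacing each input of $F$ by a copy of $G$ on fresh variables. An assignment is accepted exactly when the set of accepting copies of $G$ is accepted by $F$. Therefore
$$\operatorname{opt}(F\circ G)=\operatorname{opt}(F)\operatorname{opt}(G).$$
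If $F$ has $m$ inputs, then $\operatorname{size}(F\circ G)\le\operatorname{size}(F)+m\operatorname{size}(G)$.

Fix an integer $A$ with $2\le A\le\sqrt n$. Put $a_1=1$ and $G_1=C_n$. While $a_i<A$, define
$$m_i=n^{\lceil a_i/c\rceil},\qquad G_{i+1}=C_{m_i}\circ G_i,\qquad a_{i+1}=a_i+\lceil a_i/c\rceil .$$
Proposition 5 applies because $n\le m_i\le n^A\le2^{n/2}$. The circuit $G_i$ has $n^{a_i}$ inputs.

We have $(1+1/c)a_i\le a_{i+1}\le2a_i$. So the process stops at an index $r=O(\log A)$ with $A\le a_r<2A$.

Since $\operatorname{size}(C_{m_i})\le m_i^c\le n^{a_i+c}$,
$$\frac{\operatorname{size}(G_{i+1})}{n^{a_{i+1}}}\le\frac{\operatorname{size}(G_i)}{n^{a_i}}+n^c .$$
Hence $N=\operatorname{size}(G_r)$ satisfies $n^A\le N\le r\,n^{a_r+c}$. The construction takes time $n^{O(A)}$.

If $\varphi$ is satisfiable, then $\operatorname{opt}(G_r)\le n^{cr}$. Otherwise,
$$\operatorname{opt}(G_r)\ge \frac{n^{a_r}}{2^r}\ge \frac{N}{r2^rn^c}.$$
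So for an absolute constant $c'$ and $g=n^{c'\log A}$, the optimum is at most $g$ in the first case and at least $N/g$ in the second. It remains to choose $A$.

1. Take a constant $A$ with $c'\log A\le\varepsilon A$. Then $g\le N^\varepsilon$, and the reduction runs in polynomial time.

2. Take $A=\lceil(\log n)^{2/\varepsilon}\rceil$. For large $n$ we have $\log g\le\log^2n\le(\log N)^\varepsilon$. The reduction runs in quasipolynomial time.

3. If $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$, then for some $\delta\in(0,1)$, 3-SAT has no $O(2^{n^\delta})$-time algorithm. Take $A=\lceil n^{\delta/2}\rceil$. Then $\log\log N\ge(\delta/2)\log n$, so $\log g\le(4c'/\delta^2)(\log\log N)^2$. A polynomial-time distinguisher would solve 3-SAT in time $2^{O(n^{\delta/2}\log n)}$, a contradiction. ∎

## 4. Networks in which every node may be seeded

In TSS, a solution may seed internal gates, including the output. The usual remedy is to make many copies of the whole circuit, which would lose the optimal exponent. We instead use many small circuits on overlapping inputs.

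A *network* is a loopless digraph, possibly with parallel arcs, with two kinds of nodes:

- OR nodes, with in-degree at least one and threshold 1;
- AND nodes, with in-degree exactly two and threshold 2.

A node becomes active when the number of its in-arcs with active tails reaches its threshold. A *key* is a seed set that activates every node, and $\operatorname{key}(\mathcal N)$ is the least size of a key.

In a network or a TSS instance, a set is *closed* if seeding it activates nothing else. The *closure* of a seed set is the set it eventually activates. A process that starts inside a closed set never leaves it.

**Proposition 7.** Let $r$ be an integer with $2\le r\le\sqrt n$, and put $m=n^r$. In time $m^{O(r)}$ one can construct a network $\mathcal N$, with at least $m^r$ nodes and at most $m^{r+c}$ arcs, such that:

- if $\varphi$ is satisfiable, some set of at most $m^c$ OR nodes activates $\mathcal N$ within $m^c$ rounds;
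- if $\varphi$ is unsatisfiable, then $\operatorname{key}(\mathcal N)\ge m^{r-2}$.

*Proof.* Number the inputs of $C_m$ by $[m]$. Create an OR node for each point of $[m]^r$.

For each axis-parallel line $\ell$, add a private copy of the gates of $C_m$. Its input $u$ is the point of $\ell$ whose varying coordinate equals $u$. Add an arc from the output gate of this copy to every point of $\ell$.

There are $rm^{r-1}$ lines. So there are at most $rm^{r-1}(2m^c+m)\le m^{r+c}$ arcs.

*Satisfiable case.* Let $C_m$ accept $Y$, where $|Y|\le n^c$. Seed $Y^r$, which has at most $n^{cr}=m^c$ points.

Suppose $[m]^{i-1}\times Y^{r-i+1}$ is active. Consider a line in direction $i$ contained in $[m]^i\times Y^{r-i}$. Its inputs indexed by $Y$ are active, so the whole line is active within $n^c+1$ more rounds.

After $r$ such phases all points are active. All gates follow within $n^c$ rounds, since every gate is true on the all-ones input. The total is at most $(r+1)(n^c+1)\le m^c$ rounds.

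*Unsatisfiable case.* Let $S$ be a key. Form $S'\subseteq[m]^r$ by keeping the points of $S$ and replacing each gate of $S$ by all points of its line. Then $|S'|\le m|S|$.

Suppose $|S'|<(m/2)^r$. The real polynomials in $r$ variables, of degree less than $m/2$ in each variable, form a space of dimension $(m/2)^r$. So some nonzero polynomial $f$ in this space vanishes on $S'$.

Let $Z_0$ be the set of zeros of $f$ in $[m]^r$. By the degree bound, $Z_0\ne[m]^r$. By the same bound, every axis-parallel line either lies in $Z_0$ or meets it in fewer than $m/2$ points.

Let $Z$ consist of $Z_0$ and, for every line $\ell$, the gates of its copy that are true on input $Z_0\cap\ell$. Then $S\subseteq Z$, because the line of a seeded gate lies entirely in $Z_0$.

The set $Z$ is closed. No further gate can be activated, by the definition of $Z$. If the output gate of $\ell$ lies in $Z$, then $|Z_0\cap\ell|>m/2$ by Proposition 5, and so $\ell\subseteq Z_0$. Thus no further point can be activated either.

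Since $Z$ omits a point, $S$ is not a key, a contradiction. Hence
$$|S|\ge(m/2)^r/m\ge m^{r-2},$$
where the last step uses $2^r\le m$. ∎

**Choice of parameters.** In the next two sections we transform $\mathcal N$, in time polynomial in its size, into instances satisfying
$$m^r\le N\le m^{r+O(1)},\qquad
\operatorname{opt}\ \begin{cases}\le m^{O(1)}&\text{if $\varphi$ is satisfiable,}\\ \ge m^{r-O(1)}&\text{otherwise.}\end{cases}\tag{7}$$
The implied constants are independent of $r$. This is a gap of $g$ versus $N/g$, with $g=m^{O(1)}$.

- For a large enough constant $r$, we have $g\le N^{O(1/r)}\le N^\varepsilon$. The reduction runs in polynomial time.
- For $r=\lceil(\log n)^{1/\varepsilon}\rceil$, we have $\log g=O(r\log n)$, whereas $(\log N)^{1/2+\varepsilon}\ge r^{1+2\varepsilon}\ge r\log^2n$. The reduction runs in quasipolynomial time.

So (7) implies both hardness claims of Theorem 2.

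## 5. Proof of Theorem 2

We use the following observation several times.

**Lemma 8.** Suppose the vertices of a network or TSS instance are partitioned into nonempty parts $B_v$, indexed by the nodes of a network $\mathcal N$. Suppose that $B_Z=\bigcup_{v\in Z}B_v$ is closed whenever $Z$ is closed in $\mathcal N$. Then every seed set activating the whole instance has at least $\operatorname{key}(\mathcal N)$ elements.

*Proof.* Let $S$ be the set of nodes whose parts contain a seed, and let $Z$ be its closure. The process stays in $B_Z$. So $Z$ contains every node, and $S$ is a key. ∎

### Degree reduction

Replace each node $v$ of $\mathcal N$ by a directed path $B_v$, as follows.

- If $v$ is an AND node, the path begins with one AND node, which receives both in-arcs of $v$.
- If $v$ is an OR node, the path begins with one OR node per in-arc of $v$, each receiving that arc.
- In both cases, the path continues with one OR node per out-arc of $v$, each emitting that arc.

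Lemma 8 applies to these parts. Conversely, given a key of $\mathcal N$, seed the first nodes of the corresponding paths. By induction along the original process, all emitting nodes become active. Then all receiving nodes do too.

So the key size is unchanged, and the number of arcs grows by a constant factor. For the rest of this section we may assume that in-degree plus out-degree is at most 3 at every node.

Each graph below has size linear in that of $\mathcal N$, and optimum within a constant factor of $\operatorname{key}(\mathcal N)$. This gives (7).

### (a) Subcubic graphs

Keep each node as a vertex, with its threshold. Replace each arc $u\to v$ by a *diode*. This consists of new vertices $d_1,d_2,d_2',d_3$ and the edges
$$ud_1,\quad d_1d_2,\quad d_1d_2',\quad d_2d_3,\quad d_2'd_3,\quad d_3v .$$
The vertex $d_3$ has threshold 2, and the other three have threshold 1. The resulting graph $G$ is bipartite and has maximum degree 3.

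An active $u$ activates the whole diode, which gives $v$ an active neighbour. So every key is a target set.

For the converse, let $B_u$ consist of $u$ and the diodes of its out-arcs. Let $Z$ be closed and $u\notin Z$. In a diode of $B_u$, only $d_3$ can have a neighbour in $B_Z$, and it has at most one. The neighbours of $u$ in $B_Z$ correspond to arcs from $Z$ to $u$, so there are fewer of them than the threshold of $u$.

Thus $B_Z$ is closed. By Lemma 8, the optimum equals $\operatorname{key}(\mathcal N)$.

### (b) Uniform threshold $\rho$

Give weight $\rho$ to every arc entering an OR node. Give weights $1$ and $\rho-1$ to the two arcs entering an AND node.

Replace each node $v$ by a set $K_v$ of $\rho$ vertices. For each arc $u\to v$ of weight $\omega$ and each $z\in K_v$, add $\omega$ *probes*, each adjacent to $z$ and to all of $K_u$. All thresholds are $\rho$. The graph is bipartite, and its degrees are at most $2\rho^2+2\rho$.

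A fully active $K_u$ activates the probes of its out-arcs. By the choice of weights, the sets $K_v$ then simulate the network. So seeding $K_v$ for every $v$ in a key activates the graph.

Let $B_u$ consist of $K_u$ and the probes of its out-arcs. Let $Z$ be closed and $u\notin Z$. A probe in $B_u$ has at most one neighbour in $B_Z$. For a vertex of $K_u$, the number of neighbours in $B_Z$ is the total weight of the arcs from $Z$ to $u$, which is less than $\rho$.

By Lemma 8, the optimum lies between $\operatorname{key}(\mathcal N)$ and $\rho\operatorname{key}(\mathcal N)$.

### (c) Majority thresholds

Start with the graph $G$ from (a). Add two hubs, each adjacent to every vertex of $G$. Attach $2t(v)+1-\deg_Gv\ge0$ leaves to each vertex $v$ of $G$. If the hubs have even degree, attach one leaf to each hub.

All degrees are now odd, so the two majority rules coincide. A vertex $v$ of $G$ has degree $2t(v)+3$ and majority threshold $t(v)+2$. Hence a target set of $G$, together with both hubs, is a target set of the new graph.

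Conversely, take a target set of the new graph. Let $S$ consist of the vertices of $G$ that are seeded or have a seeded leaf, and let $Z$ be the closure of $S$ in $G$. The set formed by $Z$, the hubs, and all leaves attached to these vertices is closed and contains every seed. Hence $Z=V(G)$.

So the optimum lies between $\operatorname{key}(\mathcal N)$ and $\operatorname{key}(\mathcal N)+2$.

### (d) Power domination

Describe $\mathcal N$ by rules $X\Rightarrow v$. An OR node $v$ has a rule $\{u\}\Rightarrow v$ for each in-neighbour $u$. An AND node has one rule, in which $X$ is its set of in-neighbours. In every rule, $|X|\le2$ and $v\notin X$.

Build a graph with the following vertices:

- two *twins* $v,v'$ for each node $v$;
- for each node $v$, a *check* adjacent to $v$ and $v'$;
- for each rule $X\Rightarrow v$, a *check* adjacent to $v$ and to both twins of every node in $X$;
- a hub adjacent to all checks.

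Choose the hub and the vertices $v$ of a key. All checks are observed at once. Whenever $v$ is observed, the check of that node makes $v'$ observed. Whenever all twins of $X$ are observed, the check of $X\Rightarrow v$ makes $v$ observed. So the optimum is at most $\operatorname{key}(\mathcal N)+1$.

Conversely, let $S'$ be power dominating. Let $S$ be the set of nodes with a twin in the closed neighbourhood of $S'$. Then $|S|\le3|S'|$. Let $Z$ be the closure of $S$, and let $O$ consist of the hub, all checks, and both twins of every node in $Z$.

The set $O$ contains every initially observed vertex. Moreover, no vertex of $O$ has exactly one neighbour outside $O$:

- The hub and the twins in $O$ have none.
- The check of a node has zero or two.
- The check of $X\Rightarrow v$ has at least two if $X\not\subseteq Z$. Otherwise $v\in Z$, and it has none.

So observation never leaves $O$, and $S$ must be a key. The optimum is therefore at least $\operatorname{key}(\mathcal N)/3$. This completes the proof of Theorem 2. ∎

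## 6. Proof of Theorem 3

With a finite window, the two inputs of an AND node may arrive too far apart. As in [11], we correct this with delay paths. The arrival times are unknown to the reduction, so we provide every possible delay.

### Construction

Take $\mathcal N$ from Proposition 7, without degree reduction. Put $T=m^c$ and $L=2T$. For each AND node $v$, with in-arcs from $x$ and $y$, do the following.

1. Delete these two arcs and give $v$ threshold 1.
2. Add private directed paths $x=x_0\to x_1\to\dots\to x_L$ and $y=y_0\to y_1\to\dots\to y_L$. The new nodes have threshold 1.
3. For all $0\le i,j\le L$, add a *detector* $z_{ij}$ of threshold 2. It receives one arc from $x_i$, one from $y_j$, and two parallel arcs from $v$. It sends one arc to $v$.

Now replace every arc by a diode, as in Section 5(a). The graph has $m^r\le N\le m^{r+O(1)}$ vertices, and its thresholds lie in $\{1,2\}$.

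### Unsatisfiable case

Put each original node $v$ in a part $B_v$. In the gadget above, put the nodes $x_i$ in $B_x$, the nodes $y_j$ in $B_y$, and the detectors in $B_v$. Put each diode in the part containing its tail.

Let $Z$ be closed in $\mathcal N$. If an AND node $v$ is outside $Z$, then $x$ or $y$ is outside $Z$. So each detector of $v$ has at most one in-arc from $B_Z$. No threshold-1 node outside $B_Z$ has an in-arc from $B_Z$. The diodes behave as in Section 5(a). Therefore $B_Z$ is closed.

A window only reduces the number of neighbours that count, so the window process also stays inside every closed set containing its seeds. By Lemma 8, every target set has at least $m^{r-2}$ vertices, for every $\lambda$.

### Satisfiable case

Use the seeds of Proposition 7, and fix any $\lambda\ge1$.

No diode contains a seed, and the head of a diode cannot activate $d_3$ by itself. So a diode stays inactive until its tail is activated, say in round $k$. Then $d_1$ is activated in round $k+1$, both $d_2$ and $d_2'$ in round $k+2$, and $d_3$ in round $k+3$. The vertex $d_3$ first counts for the head in round $k+4$.

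It follows by induction that the nodes of the digraph are activated only in rounds divisible by 4. Write $4\tau(v)$ for the activation round of a node $v$, with $\tau(v)=\infty$ if there is none. Then:

- **(i)** An unseeded node $v$ of threshold 1 has $\tau(v)=1+\min_{u\to v}\tau(u)$.
- **(ii)** If two in-arcs of a detector $z$ have tails with the same value $\tau=k$, then $\tau(z)\le k+1$.

We claim that if $v$ is active by round $k\le T$ in $\mathcal N$, then $\tau(v)\le2k$. We use induction on $k$. The claim is clear for seeds, and it follows from (i) for OR nodes.

Let $v$ be an AND node. By induction, $\tau(x),\tau(y)\le2k-2\le L$. By (i), $\tau(x_i)=\tau(x)+i$ and $\tau(y_j)=\tau(y)+j$. So there are $i,j\le L$ with
$$\tau(x_i)=\tau(y_j)=2k-2.$$
By (ii), $\tau(z_{ij})\le2k-1$. By (i), $\tau(v)\le2k$. This proves the claim.

Thus every original node has $\tau\le2T$, and every path node has $\tau\le4T$. Every detector has $\tau\le2T+1$, by (ii) applied to its two arcs from $v$. All vertices, including those of the diodes, are therefore active by round $16T+3=m^{O(1)}$.

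The seed set has at most $m^c$ elements and does not depend on $\lambda$. Taking $r$ to be a sufficiently large constant proves the theorem. ∎

## 7. What remains open

Theorems 1 and 2 show that the optimal approximation exponent is 1 for all the problems considered, unless $\mathrm P=\mathrm{NP}$. They do not determine the lower-order factor, which lies between the stated bounds and the $O(N/\log N)$ algorithm. Our circuits reuse gates and have unbounded depth, so the results give no polynomial hardness for monotone formulas, fixed-depth MMSA, or Label Cover.
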